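\documentclass[12pt]{amsart}
\usepackage{fullpage}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}

\newtheorem{theo}{Theorem}[section]
\newtheorem{cor}[theo]{Corollary}
\newtheorem{propo}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{rem}[theo]{Remark}
\newtheorem{hyp}{Assumption}

\begin{document}

\title[An Eyring--Kramers law without reversibility]{An Eyring--Kramers law without reversibility, and transition times of splitting schemes for the stochastic Allen--Cahn equation}
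\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the exponentially long time that a numerical scheme for the one-dimensional stochastic Allen--Cahn equation, with space-time white noise of small intensity $\eps$, needs to change phase. Time discretization breaks the reversibility on which proofs of the Eyring--Kramers law rely.

We prove such a law without reversibility, for smooth maps of a Banach space driven by small Gaussian noise, when the optimal paths are nondegenerate. For irreversible diffusions with additive noise, this yields the formula predicted by Bouchet and Reygner.

For the Allen--Cahn equation the assumptions are verified, and the law is uniform in the step size $h$. The mean transition time of a splitting scheme equals the exact one multiplied by $(1+o(1))\exp((ch+O(h^2))/\eps)$, with an explicit constant $c$, which vanishes when the stochastic convolution is sampled exactly. For a discrete gradient scheme, the relative error tends to zero with no relation between $h$ and $\eps$.
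\end{abstract}

\maketitle

\section{Introduction}

This article concerns the metastable behavior of time discretizations of the stochastic partial differential equation
\[
\frac{\partial u}{\partial t}=\frac{\partial^2u}{\partial\xi^2}+u-u^3+\sqrt{2\eps}\,\dot W,\qquad \xi\in(0,L),
\]
where $\dot W$ is space-time white noise, the boundary conditions are of Dirichlet type, and $\eps$ is small.

When $L>\pi$ there are two stable phases. The solution passes from one to the other after a time of order $e^{V/\eps}$, where $V$ is an energy barrier \cite{FJL}. The Eyring--Kramers law sharpens this statement: the mean transition time is equivalent to a constant times $e^{V/\eps}$. It was proved for gradient diffusions in \cite{BEGK}, uniformly in a spatial discretization in \cite{BBM}, and for one-dimensional SPDEs in \cite{Barret,BG13}. These transitions are a benchmark for rare event algorithms in infinite dimension \cite{BGGR,RBS}, and such algorithms run on time-discrete schemes.

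\bigskip

Br\'ehier and Gouden\`ege \cite{BG19} analyzed splitting schemes in which the nonlinear part is solved exactly. The strong order $1/4$ and the weak order $1/2$ that they conjectured were obtained in \cite{BCH,BG20}, and higher orders in \cite{DGK,AGK}. These results bound absolute errors on bounded time intervals. They do not control an event of probability $e^{-V/\eps}$ unless the step is exponentially small. Large deviation principles for discrete dynamics \cite{Kifer,CCHJ} give only the exponent. It is thus natural to ask how small the step must be, in terms of $\eps$, for a scheme to compute transition times with a small \emph{relative} error.

The obstacle is that the invariant distribution of a scheme is unknown, and that detailed balance is not available. This is a general difficulty in metastability. The Eyring--Kramers law has been proved for irreversible diffusions which preserve an explicit Gibbs measure \cite{LMS,LPM,LS}. Beyond this class, the results that we know of for transitions through a saddle point are formal: see \cite{MS,BR} for diffusions and \cite{RT} for noisy maps. In particular, Bouchet and Reygner \cite{BR} predicted a general formula for the prefactor.

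\bigskip

Our main result, Theorem~\ref{theo:main}, is an Eyring--Kramers law which uses no invariant distribution. It holds in infinite dimension, and is uniform under small perturbations of the dynamics, including those which break the invariance under continuous time shifts. It has three consequences.
\begin{itemize}
\item We find the relative error of the three splitting schemes of \cite{BG19} (Corollary~\ref{cor:split}). With the exponential integrator, and with the implicit one if $L<2\pi$, it vanishes if and only if $h=o(\eps)$. If the stochastic convolution is sampled exactly, $h=o(\sqrt\eps)$ is enough.
\item A discrete gradient scheme has exactly the right barrier, and its relative error vanishes as $h,\eps\to0$ in any manner (Corollary~\ref{cor:dg}).
\item The formula of Bouchet and Reygner holds for diffusions with additive noise whose quasipotential is smooth along the optimal path (Corollary~\ref{cor:BR}).
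\end{itemize}

The proof takes place in the space of noise sequences. There, the noises which drive the system to the saddle form a smooth hypersurface, which we construct by Lin's method \cite{Lin}. Its crossings are counted with the Kac--Rice formula and Laplace's method on Wiener space \cite{BA}, and they form an approximate Poisson process. Fixing the time shift by a linear condition is the collective coordinate device of the physics literature. Formal prefactors of the same determinantal type appear in \cite{SGG}.

\bigskip

Section~\ref{sec:setting} contains the general assumptions and the facts needed on the Allen--Cahn equation. The schemes are defined in Section~\ref{sec:schemes}, where the assumptions are verified. The results are stated in Section~\ref{sec:statements} and proved in Sections~\ref{sec:proof} and~\ref{sec:cor}. Two auxiliary results are proved in the appendix.

\section{Setting}\label{sec:setting}

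Let $E$ and $B$ be separable Banach spaces. Let $W=(W_n)_{n\in\Z}$ be independent, identically distributed, centered Gaussian variables in $B$, whose Cameron--Martin space $H$ is dense in $B$. The embedding $H\subset B$ is compact. The space $\bH=\ell^2(\Z;H)$ has norm $|\cdot|$ and inner product $\langle\cdot,\cdot\rangle$. For a sequence $v$ in $B$ or $E$, set
\[
\|v\|_\beta=\sup_{n\in\Z}e^{-\beta|n|}\|v_n\|,\qquad \beta\ge0.
\]
Let $\bB_\beta$ be the space of sequences in $B$ such that $e^{-\beta|n|}\|v_n\|\to0$. For $\beta>0$, $W$ is a Gaussian variable in $\bB_\beta$ with Cameron--Martin space $\bH$, and we identify $\bB_\beta^*$ with a subspace of $\bH$. We use the Cameron--Martin formula, Fernique's theorem and the large deviation principle for Gaussian measures \cite{Bog}. The letter $C$ denotes constants independent of $\eps$ and $h$.

\subsection{Assumptions}

\subsubsection{Dynamics}

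The parameter $h$ ranges over a compact subset of $\R$ containing $0$. Given an open set $\cO\subset E$, consider
\begin{equation}\label{eq:chain}
X_{n+1}=F_h(X_n,\sqrt\eps\,W_n),\qquad \tau=\inf\{n\ge0:X_n\in\cO\}.
\end{equation}

\begin{hyp}\label{h1}
The maps $F_h:E\times B\to E$ are smooth. On bounded sets, they and their derivatives of each order are bounded uniformly in $h$, and are continuous in $h$ for uniform convergence. For some $\kappa<1$,
\[
\|F_h(x,w)\|\le\kappa\|x\|+C(1+\|w\|)^C .
\]
The map $\psi=F_0(\cdot,0)$ sends bounded sets to relatively compact sets. It has a fixed point $x_-\notin\overline\cO$ at which $D\psi$ has spectral radius less than $1$.
\end{hyp}

Fix a closed ball $U_*$ centered at $x_-$, for a suitable equivalent norm, and $\delta_*>0$, such that $U_*\cap\overline\cO=\emptyset$ and $F_h(\cdot,w)$ is a uniform contraction of $U_*$ into its interior when $\|w\|\le\delta_*$ and $h$ is small. All balls centered at $x_-$ refer to this norm.

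\subsubsection{Instantons}

A \emph{control} is an element $w\in\bH$, and its \emph{action} is $\frac12|w|^2$. Its \emph{orbit} is the unique solution of $x_{n+1}=F_0(x_n,w_n)$ which tends to $x_-$ as $n\to-\infty$. The control is an \emph{escape} if its orbit meets $\overline\cO$, or does not tend to $x_-$ as $n\to+\infty$. Let $V$ be the infimum of the actions of escapes. An escape of action $V$ is an \emph{instanton}.

\begin{hyp}\label{h2}
\begin{enumerate}[(a)]
\item We have $0<V<\infty$. The instantons form finitely many disjoint smooth injective curves $\theta\in\R\mapsto w(\theta)\in\bH$, with $\dot w(\theta)\ne0$ and $w_n(\theta+1)=w_{n-1}(\theta)$.
\item On each curve, the orbits $x(\theta)$ are continuous in $\theta$ for $\|\cdot\|_0$, avoid $\overline\cO$, and converge as $n\to+\infty$ to a fixed point $x_*\notin\overline\cO$ of $\psi$.
\item $D\psi(x_*)$ has a simple eigenvalue larger than $1$, with eigenvector $e$, and the rest of its spectrum lies in the open unit disc. On the branch of the unstable manifold tangent to $+e$, the trajectories of $\psi$ enter $\cO$. On the other branch, they avoid $\overline\cO$ and tend to $x_-$.
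\item For some $V'<V$, every point of $E$ can be steered into $\cO$ or into the interior of $U_*$, in finitely many steps, with action less than $V'$.
\end{enumerate}
\end{hyp}

When $F_0$ is the time-one map of an autonomous equation, $\theta$ is the time shift. We drop the index of the curve from the notation.

\subsubsection{Nondegeneracy}

The following lemma, proved in the appendix, constructs a function whose sign decides whether a transition occurs.

\begin{lemma}\label{lem:G}
Under Assumptions~\ref{h1} and~\ref{h2}, there are $n_*\in\N$ and $\beta,\delta_0>0$ with the following properties, for $\theta\in[0,1]$, $h$ small and $\|w-w(\theta)\|_0<\delta_0$.
\begin{enumerate}[(i)]
\item The system
\begin{equation}\label{eq:lin}
x_{n+1}=F_h(x_n,w_n)-G\,e\,\one_{n=n_*},\qquad n\in\Z,
\end{equation}
has a unique solution $(x,G)=(x_h(w),G_h(w))$ near $(x(\theta),0)$ in $\ell^\infty(\Z;E)\times\R$. It is smooth in $w$. For $1\le j\le3$, $D^jG_h(w)$ extends to a $j$-linear form on $\bB_\beta$, which is uniformly bounded and is continuous in $(h,w)$.
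\item Let $m$ be large, and let $X_{n+1}=F_h(X_n,w_n)$ for $n_0\le n<m$, where $n_0\in[-m,-m/2]$ and $X_{n_0}\in U_*$. Then $X_n\notin\cO$ for $n_0\le n\le0$. If $G_h(w)>e^{-\sqrt m}$, then $X$ enters $\cO$ before time $m/8$. If $G_h(w)<-e^{-\sqrt m}$, then $X$ avoids $\cO$ up to time $m$, and $X_n\in U_*$ for $m/8\le n\le m$.
\end{enumerate}
\end{lemma}

For other values of $\theta$, we define $G_h$ by an integer shift. We write $\nabla G_h\in\bB_\beta^*\subset\bH$ for the gradient.

\begin{hyp}\label{h3}
For every instanton $w=w(\theta)$ there is $\mu>0$ such that $w=\mu\nabla G_0(w)$, and
\[
|v|^2>\mu D^2G_0(w)(v,v)\qquad\text{for all }v\in\bH\setminus\R\dot w(\theta)\text{ with }\langle w,v\rangle=0 .
\]
\end{hyp}

This says that the minimum of the action on $\{G_0=0\}$ is nondegenerate, apart from the shift. In particular, instantons belong to $\bB_\beta^*$ and decay exponentially.

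\subsection{Allen--Cahn equation}

Let $L>\pi$, $L\ne2\pi$. Let $E$ be the space of continuous functions on $[0,L]$ which vanish at both ends. We write $(\cdot,\cdot)$ and $\|\cdot\|_{L^2}$ for the inner product and norm of $L^2(0,L)$. With $A$ the Dirichlet Laplacian and $f(z)=z-z^3$, the equation reads
\begin{equation}\label{eq:AC}
dX=AX\,dt+f(X)\,dt+\sqrt{2\eps}\,dW .
\end{equation}
The drift is $-\nabla\cE$, where $\cE(x)=\int_0^L\bigl(\frac12|\partial_\xi x|^2-\int_0^{x(\xi)}f\bigr)d\xi$.

We recall the structure of the deterministic flow \cite[Section~5.3]{Henry}. Every trajectory converges to an equilibrium. The equilibria are $0$, which is linearly unstable, and $\pm u_j$ for $1\le j<L/\pi$. The function $u_j$ has $j-1$ interior zeros and is hyperbolic, with Morse index $j-1$. It consists of $j$ copies, with alternating signs, of the minimizer of $\cE$ on an interval of length $L/j$. By scaling, $\cE(u_1)<\cE(u_2)<\dots<\cE(0)$.

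The stable phases are $x_\pm=\pm u_1$, with $u_1>0$. The lowest saddles are $x_*=0$ if $L<2\pi$, and $x_*=\pm u_2$ if $L>2\pi$. They are hyperbolic of index one, with a positive unstable eigenfunction $e$. By the comparison principle, one branch of the unstable manifold increases to $x_+$, and the other decreases to $x_-$. Let $\gamma$ be the second branch with time reversed:
\[
\dot\gamma=-A\gamma-f(\gamma)>0,\qquad \gamma(-\infty)=x_-,\qquad\gamma(+\infty)=x_* .
\]
The two paths obtained when $L>2\pi$ are mirror images of each other. The target $\cO$ is a small open ball of $E$ centered at $x_+$, whose closure lies in the basin of $x_+$.

We also use a bounded smooth function $f_\flat$, with bounded derivatives, such that $f_\flat=f$ on $[-2,2]$ and $zf_\flat(z)<0$ for $|z|>1$. By the maximum principle, replacing $f$ with $f_\flat$ changes neither the equilibria nor $\gamma$.

\section{Numerical schemes}\label{sec:schemes}

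The step size is $h$, with $h^{-1}\in\N$ large, and $t_k=kh$. The value $h=0$ stands for the exact equation.

\subsection{Splitting schemes}

Let $\Phi_h(z)=z\bigl(z^2+(1-z^2)e^{-2h}\bigr)^{-1/2}$ be the flow of $\dot z=f(z)$, and let $\Delta W_k=W(t_{k+1})-W(t_k)$. The schemes of \cite{BG19} are
\begin{equation}\label{eq:split}
X^{k+1}=S_h\Phi_h(X^k)+\sqrt{2\eps}\,\Gamma_k,
\end{equation}
with one of the choices
\[
\begin{array}{lll}
\text{exact:}&S_h=e^{hA},&\Gamma_k=\int_{t_k}^{t_{k+1}}e^{(t_{k+1}-s)A}dW(s),\\[2pt]
\text{exponential:}&S_h=e^{hA},&\Gamma_k=S_h\Delta W_k,\\[2pt]
\text{implicit:}&S_h=(I-hA)^{-1},\quad&\Gamma_k=S_h\Delta W_k .
\end{array}
\]

\subsection{A discrete gradient scheme}

Set $R_h=\int_0^he^{sA}ds$ and $\bar f(z,z')=\int_0^1f_\flat((1-s)z+sz')\,ds$. We also consider
\begin{equation}\label{eq:dg}
X^{k+1}=e^{hA}X^k+R_h\bar f(X^k,X^{k+1})+\sqrt{2\eps}\int_{t_k}^{t_{k+1}}e^{(t_{k+1}-s)A}dW(s).
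\end{equation}
For small $h$, this equation is solved by contraction in $E$. Without noise, it is the exponential averaged vector field integrator of \cite{LW}.

\subsection{Verification of the assumptions}

Let $H=L^2((0,1)\times(0,L))$, and let $W_n$ be the white noise on the time interval $[n,n+1]$. The states $X_n=X^{n/h}$ at integer times form a chain \eqref{eq:chain}. For the schemes, as for the equation, $\tau$ is the first integer time at which the state lies in $\cO$.

\begin{propo}\label{prop:reg}
There is a space $B$ such that Assumption~\ref{h1} holds for each scheme \eqref{eq:split}, with $F_0$ the time-one map of \eqref{eq:AC}. It also holds for \eqref{eq:dg}, with $f_\flat$ in place of $f$ in \eqref{eq:AC}.
\end{propo}

The proof is in the appendix.

\begin{propo}\label{prop:AC}
Equation \eqref{eq:AC}, with $f$ or $f_\flat$, satisfies Assumptions~\ref{h2} and~\ref{h3}. The barrier is $V=\cE(x_*)-\cE(x_-)$, and the instantons are $w(\theta)=\sqrt2\,\dot\gamma(\cdot-\theta)$.
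\end{propo}

\begin{proof}
A control is a function $w\in L^2(\R\times(0,L))$, and its orbit solves $\dot x=-\nabla\cE(x)+\sqrt2w$. Completing the square gives
\begin{equation}\label{eq:square}
\frac12\int_{-\infty}^t\|w\|_{L^2}^2=\cE(x(t))-\cE(x_-)+\frac14\int_{-\infty}^t\|\dot x-\nabla\cE(x)\|_{L^2}^2 .
\end{equation}
Suppose that the action is at most $\cE(x_*)-\cE(x_-)$.

If $\sup_t\cE(x(t))<\cE(x_*)$, the orbit and its limit points lie in the union of the two open basins of $x_\pm$. By continuity they lie in the basin of $x_-$. The set of limit points is invariant under the flow, so it contains $x_-$, and $w$ is not an escape.

Otherwise, the supremum equals $\cE(x_*)$ and is attained at some $t_0\le+\infty$. By \eqref{eq:square}, $\dot x=\nabla\cE(x)$ before $t_0$, and $w=0$ after $t_0$. If $t_0$ is finite, the orbit retraces its path to $x_-$, and $w$ is not an escape. If $t_0=+\infty$, then $x$ is a translate of $\gamma$ and $w=\sqrt2\dot x$. This proves (a) and (b) in Assumption~\ref{h2}, and (c) was recalled above.

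For (d), let the flow bring the point close to an equilibrium. If this is not $x_\pm$, an arbitrarily cheap control along an unstable direction takes the energy below that of the equilibrium. This can be repeated only finitely many times.

We turn to Assumption~\ref{h3}. Let $x=\gamma(\cdot-\theta)$, $p=\dot x$ and $w=\sqrt2p$. The function $p$ decays exponentially, and solves the adjoint equation $-\dot p=(A+f'(x))p$. With $p_n=p(n)$ and derivatives taken at $(x_n,w_n)$, this means that
\begin{equation}\label{eq:adj}
(D_1F_0)^*p_{n+1}=p_n,\qquad (D_2F_0)^*p_{n+1}=w_n .
\end{equation}
Differentiate \eqref{eq:lin}, pair with $p_{n+1}$, and sum over $n$. This gives $w=\mu\nabla G_0(w)$, with $\mu=(p_{n_*+1},e)>0$.

Let $\langle w,v\rangle=0$, and take a smooth curve $w^s$ in $\bH\cap\{G_0=0\}$ with $w^0=w$ and initial velocity $v$. Its orbits $x^s$ join $x_-$ to $x_*$, so \eqref{eq:square} yields
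\[
\frac14\int_\R\|2\dot x^s-\sqrt2w^s\|_{L^2}^2=\frac12|w^s|^2-V=\frac{s^2}2\bigl(|v|^2-\mu D^2G_0(w)(v,v)\bigr)+o(s^2).
\]
If the bracket is not positive, then the bounded function $y=\partial_sx^s|_{s=0}$ satisfies $2\dot y=\sqrt2v$. Since $\dot y=(A+f'(x))y+\sqrt2v$, we get $\dot y=-(A+f'(x))y$. So $y(-t)$ solves the linearized equation along the unstable manifold of $x_*$, and is bounded as $t\to-\infty$. This manifold has dimension one. Hence $y\in\R\dot x$, and $v\in\R\dot w(\theta)$.
\end{proof}

\section{Analysis of transition times}

\subsection{Statements}\label{sec:statements}

Let Assumptions~\ref{h1}--\ref{h3} hold. Choose finitely supported functionals $\ell_\theta\in\bB_\beta^*$, smooth in $\theta$, such that $\ell_{\theta+1}$ is the shift of $\ell_\theta$ and $\ell_\theta(\dot w(\theta))=1$. They exist by a partition of unity in $\theta$. Consider the Lagrange system
\begin{equation}\label{eq:lag}
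w=\mu\nabla G_h(w)+\nu\ell_\theta,\qquad G_h(w)=0,\qquad \ell_\theta(w-w(\theta))=0 .
\end{equation}
For $h=0$, it is solved by $w(\theta)$ with $\nu=0$. Its linearization on $\ell^\infty(\Z;B)\times\R^2$ is a compact perturbation of the identity. The kernel lies in $\bH\times\R^2$, and is trivial by Assumption~\ref{h3}. So for small $h$ there is a locally unique solution $(w_h(\theta),\mu_h(\theta),\nu_h(\theta))$, continuous in $(h,\theta)$, with $w_h(\theta)\in\bB_\beta^*$. Define
\begin{align}
V_h(\theta)&=\tfrac12|w_h(\theta)|^2,\qquad Q_{h,\theta}(v)=\mu_h(\theta)D^2G_h(w_h(\theta))(v,v),\notag\\
\Lambda_h(\theta)&=\frac{1-\dot\ell_\theta(w_h(\theta)-w(\theta))}{2\pi\,|\ell_\theta|\,|g|}\;\E\,e^{\frac12Q_{h,\theta}(PW)} .\label{eq:Lambda}
\end{align}
Here $g$ is the component of $w_h(\theta)$ orthogonal to $\ell_\theta$, and $P$ is the orthogonal projection onto $\{\ell_\theta,g\}^\perp$, extended to $\bB_\beta$. Summing over the curves of instantons, set
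\[
k_h(\eps)=\sum\int_0^1\Lambda_h(\theta)\,e^{-V_h(\theta)/\eps}\,d\theta .
\]

\begin{theo}\label{theo:main}
Under Assumptions~\ref{h1}--\ref{h3}, there is $h_0>0$ such that $V_h(\theta)$ and $\Lambda_h(\theta)$ are finite, positive and continuous for $|h|\le h_0$. As $\eps\to0$, uniformly in $|h|\le h_0$ and $X_0\in U_*$,
\[
k_h(\eps)\,\E[\tau]\to1,\qquad \PP\bigl(k_h(\eps)\,\tau>t\bigr)\to e^{-t}\quad\text{for every }t\ge0 .
\]
For $h=0$, we have $V_0(\theta)=V$. Moreover, $\Lambda_0(\theta)$ takes the same value for all $\ell_\theta\in\bB_\beta^*$ with $\ell_\theta(\dot w(\theta))=1$.
\end{theo}

In particular, for $h=0$ we obtain $\E[\tau]\sim\Lambda^{-1}e^{V/\eps}$, with $\Lambda=\sum\int_0^1\Lambda_0(\theta)d\theta$.

We now state three consequences. In the first two, $T_h(\eps)$ is the mean transition time of the scheme started at $x_-$, and $T_0(\eps)$ is that of \eqref{eq:AC}.

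\begin{cor}\label{cor:split}
For the splitting schemes \eqref{eq:split}, as $h\to0$ and $\eps\to0$ in any manner,
\[
\frac{T_h(\eps)}{T_0(\eps)}=(1+o(1))\exp\Bigl(\frac{ch+O(h^2)}{\eps}\Bigr),
\]
where the $O(h^2)$ term is uniform in $\eps$, and
\[
c^{\rm exact}=0,\qquad c^{\rm expo}=\int_\R\|\partial_\xi\dot\gamma\|_{L^2}^2\,dt,\qquad
c^{\rm imp}=c^{\rm expo}+\frac{\|f(x_-)\|_{L^2}^2-\|f(x_*)\|_{L^2}^2}{4}.
\]
For the exponential scheme, and for the implicit scheme if $L<2\pi$, we have $c>0$, and the ratio tends to $1$ if and only if $h=o(\eps)$. For the exact splitting, it tends to $1$ if $h=o(\sqrt\eps)$.
\end{cor}

\begin{cor}\label{cor:dg}
For the scheme \eqref{eq:dg}, $V_h(\theta)=V$ for all $\theta$ and all small $h$. Consequently, $T_h(\eps)/T_0(\eps)\to1$ as $h\to0$ and $\eps\to0$ in any manner.
\end{cor}

\begin{cor}\label{cor:BR}
Consider $dX=b(X)dt+\sqrt{2\eps}\,\sigma\,dW$ in $\R^d$, with $b$ smooth and $a=\sigma\sigma^T$ invertible. Suppose that its time-one map satisfies Assumptions~\ref{h1} and~\ref{h2}, with a single optimal path $\gamma$ up to time shifts. Suppose that a smooth function $\cV$, defined near the closure of $\gamma$, satisfies
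\[
\nabla\cV\cdot(b+a\nabla\cV)=0,\qquad\dot\gamma=(b+2a\nabla\cV)(\gamma),
\]
and has invertible Hessians $M_-$ at $x_-$ and $M_*$ at $x_*$. Let $\lambda$ be the positive eigenvalue of $Db(x_*)$. Then, as $\eps\to0$,
\[
\E[\tau]\sim\frac{2\pi}{\lambda}\sqrt{\frac{|\det M_*|}{\det M_-}}\,\exp\Bigl(\int_\R\operatorname{div}(b+a\nabla\cV)(\gamma(t))\,dt\Bigr)\,e^{(\cV(x_*)-\cV(x_-))/\eps}.
\]
\end{cor}

\begin{rem}
If $h$ is fixed and the minima of $V_h(\cdot)$ are nondegenerate, then $k_h(\eps)$ contains an extra factor $\sqrt\eps$. We do not determine whether this happens for \eqref{eq:split}. We also leave open the necessity of $h=o(\sqrt\eps)$ for the exact splitting, and the sign of $c^{\rm imp}$ when $L>2\pi$. Multiplicative noise is not covered, since $F_h$ must be smooth on $B$.
\end{rem}

\subsection{Proof of Theorem~\ref{theo:main}}\label{sec:proof}

Set $\zeta_n=\sqrt\eps W_n$ for $n\in\Z$, $m=\lceil1/\eps\rceil$, and $k=k_h(\eps)$. Fix a small $\delta<\delta_0$, and take $h_0$ such that $\|w_h(\theta)-w(\theta)\|_0\le\delta/2$. We call $\theta\in\R$ a \emph{crossing} if
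\[
\varphi(\theta):=\ell_\theta(\zeta-w(\theta))=0
\qquad\text{and}\qquad
\|\zeta_n-w_n(\theta)\|<\delta\ \text{ for }|n-\lfloor\theta\rfloor|\le m .
\]
Let $\zeta^\theta$ be equal to $\zeta$ in this window, and to $w_h(\theta)$ outside. A crossing is \emph{successful} if $G_h(\zeta^\theta)>e^{-\sqrt m}$, and \emph{undecided} if $|G_h(\zeta^\theta)|\le e^{-\sqrt m}$. Note that $\varphi'(\theta)=\dot\ell_\theta(\zeta-w(\theta))-1$ lies in $(-\frac32,-\frac12)$ whenever $\zeta$ is within $O(\delta)$ of $w(\theta)$ in the window.

\subsubsection{Counting crossings}

\begin{lemma}\label{lem:laplace}
If $\delta$, and then $h_0$, are small enough, the expected number of successful crossings in $[0,1)$ is $(1+o(1))k$, and that of undecided crossings is $o(k)$, uniformly in $|h|\le h_0$.
\end{lemma}

\begin{proof}
Fix a sign. Let $S$ be the event that $\zeta$ satisfies the window condition at $\theta$ and that $G_h(\zeta^\theta)>\pm e^{-\sqrt m}$. By the Kac--Rice formula \cite[Theorem~6.4]{AW}, the expected number of such crossings is $\int_0^1I(\theta)d\theta$. Here $I(\theta)$ is the density of $\varphi(\theta)$ at $0$, multiplied by $\E[|\varphi'(\theta)|\one_S\mid\varphi(\theta)=0]$. The formula extends from continuous weights to $\one_S$, since both sides are measures in $(\theta,\zeta)$. By compactness, it suffices to prove that $I(\theta)e^{V_h(\theta)/\eps}$ converges to $\Lambda_{\bar h}(\bar\theta)$ along every sequence with $\eps\to0$ and $(h,\theta)\to(\bar h,\bar\theta)$.

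Write $w=w_h(\theta)$ and $Q=Q_{h,\theta}$, and let $\Pi$ be the restriction to $|n|\le m$. Apply the Cameron--Martin formula with $\Pi\zeta=\Pi w+\sqrt\eps Z$. This produces the factor $\exp(-|\Pi w|^2/2\eps-\langle w,Z\rangle/\sqrt\eps)$, and $|\Pi w|^2/2\eps=V_h(\theta)/\eps+o(1)$. The condition $\varphi(\theta)=0$ becomes $\ell_\theta(Z)=0$, with density $(2\pi\eps)^{-1/2}|\ell_\theta|^{-1}$. Under this condition, we may write
\[
Z=Z'+\sqrt\eps\,t\,\frac{\Pi g}{|\Pi g|^2},\qquad Z'=P_\eps W,
\]
where $P_\eps$ projects onto the sequences supported in the window and orthogonal to $\ell_\theta$ and $g$. The variable $t$ is independent of $Z'$, centered Gaussian, with variance $|\Pi g|^2/\eps$. By \eqref{eq:lag}, $\langle w,Z\rangle=\mu_hDG_h(w)Z=\sqrt\eps\,t$. Hence
\begin{equation}\label{eq:I}
I(\theta)e^{V_h(\theta)/\eps}=\frac{1+o(1)}{2\pi|\ell_\theta||\Pi g|}\;\E\int_\R|\varphi'(\theta)|\,\one_S\;e^{-t-\eps t^2/2|\Pi g|^2}\,dt .
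\end{equation}
When the window condition holds, $\sqrt\eps\|Z\|_0\le2\delta$, and Lemma~\ref{lem:G}(i) gives
\begin{equation}\label{eq:taylor}
\frac{\mu_h}{\eps}G_h(\zeta^\theta)=t+\tfrac12Q(Z)+O\bigl(\sqrt\eps\|Z\|_0\|Z\|_\beta^2\bigr).
\end{equation}

As operators from $\bB_{\beta/2}$ to $\bB_\beta$, the $P_\eps$ converge in norm to the projection $P$ associated with $(\bar h,\bar\theta)$. Almost surely, $\sqrt\eps\|Z\|_0\to0$ for each $t$. Also $e^{-\sqrt m}/\eps\to0$. So the integrand in \eqref{eq:I} converges almost everywhere to
\[
\bigl(1-\dot\ell_{\bar\theta}(w_{\bar h}(\bar\theta)-w(\bar\theta))\bigr)\,e^{-t}\,\one\{t>-\tfrac12Q_{\bar h,\bar\theta}(PW)\}.
\]
Integrating in $t$ gives \eqref{eq:Lambda}, for both signs.

It remains to dominate the integrand. The constants in this paragraph do not depend on $\delta$. On $S$, we have $|\eps t|=|\langle g,\sqrt\eps Z\rangle|\le C\delta$. By \eqref{eq:taylor} and Young's inequality,
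\[
-t\le1+\tfrac12Q(Z')+C\sqrt\delta\,\|Z'\|_\beta^2+C\delta^{-1/2}\eps t^2
\le1+\tfrac12Q(Z')+C\sqrt\delta\bigl(\|Z'\|_\beta^2+|t|\bigr).
\]
Let $P_0$ be the projection associated with $(0,\bar\theta)$. For $h_0$ small, and far enough along the sequence, it follows that $-t\le2+J(W)$, where
\[
J(v)=\tfrac12\max\bigl(Q_{0,\bar\theta}(P_0v),0\bigr)+C\sqrt\delta\,\|v\|_{\beta/2}^2 .
\]
The form $Q_{0,\bar\theta}$ is compact on $\bH$. By Assumption~\ref{h3}, if $\delta$ is small there is $q<1$, independent of $\bar\theta$, with $J(v)\le\frac q2|v|^2$ on $\bH$. The function $J$ is continuous and homogeneous of degree two on $\bB_{\beta/2}$. The large deviation upper bound thus gives
\[
\PP(J(W)\ge r)=\PP\bigl(J(W/\sqrt r)\ge1\bigr)\le e^{-r/q+o(r)} .
\]
So $\E e^{J(W)}<\infty$, and dominated convergence applies. The same bound shows that $\Lambda_h(\theta)$ is finite and continuous.
\end{proof}

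\subsubsection{Every transition is close to an instanton}

For an interval $I\subset\Z$ and small $\eta>0$, let $\cN(I,\eta)$ be the event that $\|\zeta\one_I-w(\theta)\|_0<\eta$ for some $\theta$. Such a $\theta$ is within a bounded distance of $I$, and we may take it in an $\eta$-net if $\eta$ is replaced with $C\eta$. Then $\langle w(\theta),\zeta\one_I\rangle\ge2V-C\eta$. This Gaussian variable has variance at most $2V\eps$, so
\begin{equation}\label{eq:near}
\PP(\cN(I,\eta))\le C_\eta|I|\,e^{-(V-C\eta)/\eps}.
\end{equation}

\begin{lemma}\label{lem:compact}
For every $\eta>0$, there are a closed ball $U\subset U_*$ centered at $x_-$, an integer $N$, and $c',\eta',h_0>0$, such that the following holds for $|h|\le h_0$. Suppose that $X_0\in U$ and $X_n\notin U$ for $1\le n\le N\wedge\tau$. Suppose that $(\zeta_n)_{0\le n<N}$ is uniformly within $\eta'$ of a control of action at most $V+c'$. Then $\cN([0,N),\eta)$ occurs.
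\end{lemma}

\begin{proof}
Suppose not. Let $U_j$ be balls of radii $\rho_j\to0$, and let $U_j'$ have half the radius. A trajectory of $F_0$ with action at most $V+1$ leaves $U_*$ at most $C$ times, since each exit requires $\|w_n\|>\delta_*$. It cannot stay in $U_*\setminus U_j'$ for more than some $T_j\ge1$ consecutive steps, since it would meet a long run of tiny controls.

Take counterexamples with $U=U_j$, $N=jT_j$ and $c'=1/j$. Choose $\eta'$ and $h_0$ so small that $\eta'\to0$ and that, up to time $N$, the chain stays within $\rho_j/2$ of the trajectory $x^j$ of $F_0$ driven by the nearby control $w^j$. Extend $w^j$ by zero. Then $x^j$ avoids $U_j'$ from time $1$ to time $N\wedge\tau$.

Since $N/T_j\to\infty$, along a subsequence there is a first excursion of $x^j$ out of $U_*$ whose length tends to infinity, or which ends within $\rho_j$ of $\cO$. The earlier excursions have bounded length. Shift time so that this excursion starts at $0$, and let $w$ be a weak limit of $w^j$. Then $w^j_n\to w_n$ in $B$ for each $n$.

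For every sufficiently negative $n$ and large $j$, either $x^j_n\in U_*$, or $x^j$ starts after time $n$, within $\rho_j$ of $x_-$. By contraction in $U_*$, $x^j$ converges pointwise to the orbit of $w$. This orbit meets $\overline\cO$, or never returns to the interior of $U_*$. So $w$ is an escape of action at most $V$, hence an instanton. The norms $|w^j|$ then converge to $|w|$, so $w^j\to w$ in $\bH$. This contradicts the failure of $\cN([0,N),\eta)$.
\end{proof}

\subsubsection{The exponential law}

We fix the constants in the following order.
\begin{itemize}
\item $\delta$ satisfies Lemma~\ref{lem:laplace}, and $V-C\eta\ge3V/4$ in \eqref{eq:near} for $\eta=2\delta$.
\item $\delta_1$ is so small that, if $\|\zeta_n-w_n(\theta)\|\le2\delta_1$ for $|n-\theta|\le2m$, there is a crossing within distance $1$ of $\theta$. This is possible because $\varphi(\theta)=O(\delta_1)$ and $\varphi'<-1/2$. Let $c_1>0$ satisfy $\PP(\|\zeta_0\|>\delta_1)\le Ce^{-c_1/\eps}$.
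\item $\eta\le\delta_1$ satisfies $C\eta\le c_1/2$ in \eqref{eq:near}, and $U,N,c',\eta'$ are given by Lemma~\ref{lem:compact}.
\item $\delta_2\le\delta$ and $N'$ are such that noises of norm at most $\delta_2$ leave $U$ and $U_*$ invariant, and $N'$ consecutive ones send $U_*$ into $U$.
\item $h_0$ is small enough for all of the above, and $|V_h-V|\le\frac18\min(c_1,c',V-V')$.
\end{itemize}

Fix $t>0$ and let $T=t/k$. With probability tending to $1$, the following statements hold for all times $0\le n\le T+m$.
\begin{enumerate}[(a)]
\item The noise on $[n,n+N)$ is within $\eta'$ of a control of action at most $V+c'$.
\item If $\cN([n,n+N),\eta)$ occurs, then $\|\zeta_j\|\le\delta_1$ for all $j\notin[n,n+N)$ with $|j-n|\le3m$.
\item The interval $[n,n+m/8]$ contains $N'$ consecutive noises of norm at most $\delta_2$.
\item No crossing in $[0,T+2m]$ is undecided.
\item $\|\zeta_j\|\le\delta_2$ for $|j|\le4m$.
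\end{enumerate}
Indeed, for a given $n$, (a) fails with probability at most $e^{-(V+c'/2)/\eps}$, by the large deviation principle. By \eqref{eq:near} and independence, (b) fails with probability at most $Cme^{-(V+c_1/2)/\eps}$. Statement (c) fails with probability at most $e^{-m/(C\eps)}$. These three bounds are $o(k)$. Statement (d) follows from Lemma~\ref{lem:laplace}, and (e) from Fernique's theorem.

We work on this event. By (e), there is no crossing in $[0,2m]$, and $X_n\in U$ for $N'\le n\le4m$. We claim that, from time $N'$ up to time $\tau\wedge T$, the chain never stays out of $U$ for more than $m/3$ steps.

Suppose that this holds up to a time $n\in[4m,T]$, with $n<\tau$ and $X_n\in U$, and that the chain does not return to $U$ by time $(n+N)\wedge\tau$. By (a) and Lemma~\ref{lem:compact}, $\cN([n,n+N),\eta)$ occurs. By (b), there is a crossing $\theta$ within a bounded distance of $n$. The chain has visited $U$ between times $\lfloor\theta\rfloor-m$ and $\lfloor\theta\rfloor-m/2$, so Lemma~\ref{lem:G}(ii) applies to $\zeta^\theta$. By (d), there are two cases. If $\theta$ is successful, then $\lfloor\theta\rfloor\le\tau\le\theta+m/8$. Otherwise, the chain avoids $\cO$ and enters $U_*$, and by (c) it returns to $U$ before time $n+m/3$. This proves the claim.

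The argument also shows that a transition before time $T$ is accompanied by a successful crossing. Conversely, by the claim and Lemma~\ref{lem:G}(ii), a successful crossing $\theta\in[0,T]$ forces $\tau\le\theta+m$. Therefore, if $\theta_1$ is the first successful crossing in $[0,\infty)$,
\begin{equation}\label{eq:tautheta}
|\tau-\theta_1|\le m\qquad\text{whenever }\min(\tau,\theta_1)\le T-m .
\end{equation}

Two distinct crossings are more than $m/2$ apart. Otherwise, the two instantons would be within $2\delta$ of each other on their common window. They would then lie on the same curve with nearby phases, which contradicts $\varphi'<0$. So the indicator $Y_n$ of a successful crossing in $[n,n+1)$ has mean $(1+o(1))k$. It depends only on the noises within distance $m$ of $n$. If $0<|n-j|\le2m$, then $Y_nY_j=1$ implies two events $\cN(I,2\delta)$ on disjoint intervals of length $O(m)$. By \eqref{eq:near}, $\E[Y_nY_j]\le Cm^2e^{-3V/(2\eps)}$. The Chen--Stein bound \cite[Theorem~1]{AGG} now gives
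\[
\Bigl|\PP\Bigl(\sum_{0\le n<T}Y_n=0\Bigr)-\exp\Bigl(-\sum_{0\le n<T}\E Y_n\Bigr)\Bigr|\le CTm\bigl(k^2+m^2e^{-3V/(2\eps)}\bigr)\to0 .
\]
Since $t$ is arbitrary and $km\to0$, \eqref{eq:tautheta} yields $\PP(k\tau>t)\to e^{-t}$. All the estimates are uniform in $|h|\le h_0$ and $X_0\in U_*$.

\subsubsection{The mean}

By Assumption~\ref{h1}, $\E[\|X_{n+1}\|\mid X_n]\le\kappa\|X_n\|+C$ for $\eps\le1$. Hence $\sup_n\E\|X_n\|\le C+\|X_0\|$, and the expected time to reach a large fixed ball from $x$ is at most $C(1+\|x\|)$. The image of this ball under $\psi$ is relatively compact. By Assumption~\ref{h2}(d), finitely many controls of action less than $V'$ steer a neighborhood of this image into $U_*\cup\cO$. They still do so under small perturbations of $h$ and of the noise.

By the large deviation lower bound, the chain started in the ball reaches $U_*\cup\cO$ in a bounded number of steps with probability at least $e^{-(V+V')/(2\eps)}$, which exceeds $k$. Repeating the attempt, the expected time to reach $U_*\cup\cO$ from $x$ is at most $C(\|x\|+1/k)$. From $U_*$, we have $\PP(\tau\le1/k)\ge1/2$. Repeating again, $\E_x[\tau]\le C(\|x\|+1/k)$ for all $x\in E$. The Markov property at time $\lceil t/k\rceil$ then gives
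\[
\E\bigl[(k\tau-t)^+\bigr]\le C\,\PP(k\tau>t)+Ck .
\]
This uniform integrability proves that $k\E[\tau]\to1$.

Finally, take $h=0$. The constant $\sum\int_0^1\Lambda_0$ is the limit of $e^{V/\eps}/\E[\tau]$, so it does not depend on the family $(\ell_\theta)$. The value $\Lambda_0(\theta)$ involves $\ell_\theta$ but not $\dot\ell_\theta$. It is continuous in $\ell_\theta$ for the norm of $\bB_{\beta/2}^*$, by the domination in Lemma~\ref{lem:laplace}. Changing the family on a short interval of phases shows that $\Lambda_0(\theta)$ does not depend on $\ell_\theta$. Finitely supported functionals approximate every element of $\bB_\beta^*$ in this norm. This concludes the proof. \qed

\subsection{Proof of the Corollaries}\label{sec:cor}

For the Allen--Cahn equation, Theorem~\ref{theo:main} applies by Propositions~\ref{prop:reg} and~\ref{prop:AC}. Since $\Lambda_h\to\Lambda_0$ uniformly, it only remains to study $V_h$.

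\begin{proof}[Proof of Corollary~\ref{cor:split}]
We show that $V_h(\theta)=V+ch+O(h^2)$, uniformly in $\theta$. Let $x=\gamma(\cdot-\theta)$, $p=\dot x$ and $w=\sqrt2p$. The odd $2L$-periodic extension of $x$ is smooth with bounded derivatives. The function $p$ and all its derivatives are $O(e^{-\alpha|t|})$ for some $\alpha>0$. Since $f$ and $\Phi_h$ are odd, all the functions below belong to the domain of every power of $A$.

\emph{Consistency.} By Taylor expansion, one step of the scheme started at $x(t)$, with control $w$, ends at $x(t+h)+h^2r(t)+O(h^3)$. Here
\[
r^{\rm exact}=\tfrac12\bigl((A+f'(x))f(x)-f'(x)\dot x\bigr),\qquad r^{\rm expo}=r^{\rm exact}+Ap,\qquad r^{\rm imp}=r^{\rm expo}+\tfrac12A^2x .
\]
By Gronwall's lemma, the error over a unit time interval is $O(h)$ in $E$. In particular, $d_n=F_h(x_n,w_n)-x_{n+1}$ satisfies $\|d\|_0=O(h)$.

The adjoint of a linearized step is $q\mapsto\Phi_h'(X^k)S_hq$. It is a stable first order scheme for $-\dot p=(A+f'(x))p$. Hence \eqref{eq:adj} holds for $F_h$, up to errors $O(he^{-\alpha|n|})$ in $L^2(0,L)$ and in $H$. Pairing the error recursion with $p$ also gives
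\begin{equation}\label{eq:defect}
\sum_{n}(p_{n+1},d_n)=h\int_\R(p,r)\,dt+O(h^2).
\end{equation}

\emph{The critical point moves by $O(h)$.} Since $\|d\|_0=O(h)$, we have $G_h(w)=O(h)$ and $\|x_h(w)-x\|_0=O(h)$. Differentiate \eqref{eq:lin} at $w$ and pair with $p_{n+1}$, as in Proposition~\ref{prop:AC}. This gives $\mu\nabla G_h(w)=w+O(h)$ in $\bH$. So $(w,\mu,0)$ solves \eqref{eq:lag} up to $O(h)$. It follows that $v=w_h(\theta)-w$ is $O(h)$ for $\|\cdot\|_0$, and then in $\bH$ by the first equation of \eqref{eq:lag}. The sequence $y=x_h(w_h(\theta))-x$ also satisfies $\|y\|_0=O(h)$.

\emph{The critical value.} Since $G_h(w_h(\theta))=0$,
\[
y_{n+1}=d_n+D_1F_h(x_n,w_n)y_n+D_2F_h(x_n,w_n)v_n+O(h^2).
\]
Pair with $p_{n+1}$ and sum over $n$. This gives $\langle w,v\rangle=-\sum_n(p_{n+1},d_n)+O(h^2)$. As $V_h(\theta)-V=\langle w,v\rangle+\frac12|v|^2$, the expansion follows from \eqref{eq:defect}, with $c=-\int_\R(p,r)\,dt$.

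By the adjoint equation, $2(p,r^{\rm exact})=-\frac{d}{dt}(p,f(x))$. Thus $c^{\rm exact}=0$, and $c^{\rm expo}=-\int_\R(p,Ap)\,dt$. Finally, $(p,A^2x)=\frac12\frac{d}{dt}\|Ax\|_{L^2}^2$, and $Ax=-f(x)$ at equilibria. This gives $c^{\rm imp}$. When $L<2\pi$, we have $f(x_*)=0$, so $c^{\rm imp}>0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dg}]
The numbers $V$ and $\Lambda$ are the same for $f$ and $f_\flat$, because $|\gamma|\le1$. So it suffices to prove that $V_h(\theta)=V$.

The least action needed to go from $x$ to $x'$ in one step of \eqref{eq:dg} is
\[
I_h(x,x')=\tfrac12\bigl\|\bigl(R_h(I+e^{hA})\bigr)^{-1/2}\bigl(x'-e^{hA}x-R_h\bar f(x,x')\bigr)\bigr\|_{L^2}^2 .
\]
The function $\bar f$ is symmetric, and $I-e^{hA}=-AR_h$. Therefore, for $x,x'\in H_0^1(0,L)$,
\begin{equation}\label{eq:balance}
I_h(x,x')-I_h(x',x)=\tfrac12\bigl(x'-x,\,-A(x+x')-2\bar f(x,x')\bigr)=\cE(x')-\cE(x).
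\end{equation}
The points $x_-$ and $x_*$ are fixed by the noiseless scheme. If $w\in\bH$ is near an instanton and $G_h(w)=0$, then $x_h(w)$ joins $x_-$ to $x_*$, with convergence in $H_0^1$ by smoothing. Summing \eqref{eq:balance} shows that the action of $w$ is at least $V$.

Conversely, $F_h(\cdot,0)\to\psi$ in $C^1$ on bounded sets, so the unstable manifolds of $x_*$ converge. Reversing the noiseless trajectories on the branch leading to $x_-$ gives a family of paths, continuous in $s\in\R$. At integer times they converge to $\gamma(\cdot-s)$ as $h\to0$, locally uniformly in $s$. Let $\hat w_h(s)$ be their least action controls. By \eqref{eq:balance}, the action of $\hat w_h(s)$ is exactly $V$. Any weak limit as $h\to0$ is an escape of action at most $V$ with orbit $x(s)$, so it equals $w(s)$. Since the norms agree, $\hat w_h(s)\to w(s)$ in $\bH$, locally uniformly in $s$.

For small $h$, the continuous function $s\mapsto\ell_\theta(\hat w_h(s)-w(\theta))$ therefore vanishes at some $s$ near $\theta$. This $\hat w_h(s)$ minimizes the action on $\{G_h=0\}$, so it solves \eqref{eq:lag}. By uniqueness it equals $w_h(\theta)$.
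\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:BR}]
Let $p_t=\nabla\cV(\gamma(t))$ and $M_t=D^2\cV(\gamma(t))$. Derivatives of $b$ are evaluated along $\gamma$. Differentiating the equation for $\cV$ once and twice gives
\begin{equation}\label{eq:ric}
\dot p=-Db^Tp,\qquad \dot M+M\,Db+Db^TM+2MaM+p\cdot D^2b=0 .
\end{equation}
The instanton is $w=\sqrt2\sigma^Tp$, and $V=\cV(x_*)-\cV(x_-)$. At the two equilibria, \eqref{eq:ric} gives
\begin{equation}\label{eq:lyap}
Db\,M^{-1}+M^{-1}Db^T=-2a,\qquad Db+2aM=-M^{-1}Db^TM .
\end{equation}
By the inertia theorem, $M_-$ is positive definite and $M_*$ has exactly one negative eigenvalue. As $t\to\infty$, $p_t\sim Ce^{-\lambda t}\hat p$, where $|\hat p|=1$ and $Db(x_*)^T\hat p=\lambda\hat p$. Set $\alpha=\hat p\cdot a\hat p$. By \eqref{eq:lyap}, $\hat p\cdot M_*^{-1}\hat p=-\alpha/\lambda$. So $M_*$ is positive definite on $\hat p^\perp$, with determinant $|\det M_*|\alpha/\lambda$ on that subspace.

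\emph{Assumption~\ref{h3} holds.} Pairing with $p$ gives $w=\mu\nabla G_0(w)$. If $\mu$ were negative, $(1-s)w$ would be a cheaper escape for small $s>0$, by Lemma~\ref{lem:G}(ii). Near $w$, on $\{G_0=0\}$, the action equals $V+\frac14\int|a^{-1/2}(\dot x-b-2a\nabla\cV)|^2$. As in Proposition~\ref{prop:AC}, a degenerate direction gives a bounded solution of $\dot y=(Db+2aM)y$. By \eqref{eq:lyap}, such solutions are multiples of $\dot\gamma$.

\emph{The prefactor.} We compute $\Lambda_0(0)$. The computation is the same for every phase. Pair the second derivative of \eqref{eq:lin} with $p$. On $\{\langle w,W\rangle=0\}$, we obtain
\[
Q(W)=\int_\R p\cdot D^2b(y,y)\,dt,\qquad dy=Db\,y\,dt+\sqrt2\sigma\,dW ,
\]
where $y$ is the solution with subexponential growth. For a large integer $T$, split $Q=Q_{<T}+Q_{>T}$ according to the time of integration, and choose
\[
\ell(W)=-\frac{\langle w\one_{t<T},W\rangle}{p_T\cdot ap_T}=-\frac{p_T\cdot y_T}{p_T\cdot ap_T}.
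\]
Then $\ell(\dot w(0))=1$. By \eqref{eq:Lambda}, $\Lambda_0(0)$ is the density at $0$ of $(\ell(W),\langle w,W\rangle)$, multiplied by the conditional expectation of $e^{Q/2}$. The two conditions are equivalent to $p_T\cdot y_T=0$ and $\langle w\one_{t>T},W\rangle=0$, and these two variables are independent.

We claim that $\E[e^{Q_{<T}/2};\,y_T\in dy]=\rho_T(y)\,dy$, where
\[
\rho_t(y)=\frac{\sqrt{\det M_-}}{(2\pi)^{d/2}}\exp\Bigl(-\int_{-\infty}^t\operatorname{Tr}(Db+aM)\,ds-\frac12y\cdot M_ty\Bigr).
\]
The trace is integrable on $\R$, since it vanishes at both equilibria by \eqref{eq:lyap}. By It\^o's formula and \eqref{eq:ric},
\[
\tfrac12p\cdot D^2b(y,y)\,dt=-d\bigl(\tfrac12y\cdot My\bigr)+\operatorname{Tr}(aM)\,dt+\bigl[\sqrt2\,My\cdot\sigma\,dW-My\cdot aMy\,dt\bigr].
\]
The bracket is the Girsanov exponent which adds the drift $2aMy$. The resulting linear diffusion multiplies Lebesgue measure by $\exp(-\int\operatorname{Tr}(Db+2aM))$. So the part of the weight coming from $[s,T]$ transports $\rho_s$ to $\rho_T$. Under the weighted measure, $y$ runs backward from $y_T$ with drift matrix $-(Db+2aM)$, which is stable near $x_-$ by \eqref{eq:lyap}. As $s\to-\infty$, the law of $y_s$ weighted by $e^{Q_{<s}/2}$ has density $\rho_s(y)e^{o(1)(1+|y|^2)}$, because $p$ decays exponentially and $M_-^{-1}$ is the stationary covariance at $x_-$. Letting $s\to-\infty$ proves the claim.

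Now condition on $y_T=y\in p_T^\perp$ and on $\langle w\one_{t>T},W\rangle=0$. By the exponential dichotomy at $x_*$, the form $Q_{>T}$ is bounded by $C|p_T|$ times the sum of $|y|^2$ and the squared weighted norm of the noise after time $T$. By Fernique's theorem, the conditional expectation of $e^{Q_{>T}/2}$ is $e^{o(1)(1+|y|^2)}$ as $T\to\infty$. Hence
\[
\Lambda_0(0)=\frac{p_T\cdot ap_T}{\sqrt{2\pi}\,|w\one_{t>T}|\,|p_T|}\int_{p_T^\perp}\rho_T(y)\,e^{o(1)(1+|y|^2)}\,dy .
\]
Since $|w\one_{t>T}|^2\sim\alpha|p_T|^2/\lambda$, the first factor tends to $\sqrt{\alpha\lambda/2\pi}$. Computing the Gaussian integral on $\hat p^\perp$ gives
\[
\Lambda_0(0)=\frac{\lambda}{2\pi}\sqrt{\frac{\det M_-}{|\det M_*|}}\exp\Bigl(-\int_\R\operatorname{Tr}(Db+aM)\,dt\Bigr).\qedhere
\]
\end{proof}

\appendix
\section{Proof of auxiliary results}

\begin{proof}[Proof of Lemma~\ref{lem:G}]
\emph{Choice of $n_*$.} Write vectors as $te+y$, with $y$ in the stable space of $D\psi(x_*)$, and use an adapted norm. Take a small ball $K$ around $x_*$, disjoint from $\overline\cO$, with two properties. First, every operator close to $D\psi(x)$, $x\in K$, preserves the cone $\{\|y\|\le|t|\}$, and multiplies $t$ there by a factor at least $\lambda'>1$. Second, in $K$ the map $\psi$ contracts the distance to the local unstable manifold.

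Consider a sequence with $\|X_{n+1}-\psi(X_n)\|\le\eta$, which starts within $\eta$ of $x_*$. If it leaves $K$, it does so within $C\eta$ of a compact piece of the unstable manifold. Fix $\eta$ small. By Assumption~\ref{h2}(c), within a bounded number of further steps the sequence enters $\cO$ if $t>0$ at the exit. If $t<0$, it enters $U_*$ without meeting $\cO$.

Choose $n_*$ so large that, for $\theta\in[0,1]$ and $n\ge n_*$, the quantities $\|w_{\pm n}(\theta)\|$, $\|x_{-n}(\theta)-x_-\|$ and $\|x_n(\theta)-x_*\|$ are much smaller than $\eta$, $\delta_*$ and the radius of $U_*$.

\emph{Proof of (i).} The linearization of \eqref{eq:lin} at the instanton is
\[
(y,g)\mapsto\bigl(y_{n+1}-D_1F_0(x_n,w_n)y_n+g\,e\,\one_{n=n_*}\bigr)_{n\in\Z}.
\]
It is invertible for the norms $\|\cdot\|_{\beta'}$, $0\le\beta'\le3\beta$, if $\beta$ is small. Indeed, the coefficients are contracting near $-\infty$, which determines $y_n$ for $n\le n_*$. For $n>n_*$, they are close to $D\psi(x_*)$. They therefore have an exponential dichotomy, whose stable space has codimension one and is transversal to $e$. This determines $g$ and the remaining $y_n$.

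Invertibility persists under uniformly small changes of the coefficients. The implicit function theorem, with $\beta'=0$, gives $(x_h,G_h)$. Differentiating \eqref{eq:lin} $j$ times gives the same linear system, with a right-hand side which is multilinear in the directions and in the derivatives of lower order. Inverting it with $\beta'=j\beta$ gives the stated bounds and continuity, by induction on $j$.

\emph{Proof of (ii).} Let $x=x_h(w)$ and $G=G_h(w)$. Up to time $-n_*$, both $X$ and $x$ stay in $U_*$, where the maps contract. So $\|X_n-x_n\|\le Ce^{-m/C}$ for $|n|\le n_*$. For $\delta_0$ and $h$ small, $X$ thus avoids $\cO$ up to time $n_*$, and
\[
X_{n_*+1}-x_{n_*+1}=Ge+O(e^{-m/C}).
\]
If $|G|>e^{-\sqrt m}$, this difference lies in the cone, and its coordinate $t$ has the sign of $G$. After time $n_*$, both sequences follow the same recursion, and $x$ stays within $\eta$ of $x_*$. While $X$ is in $K$, the difference therefore remains in the cone, keeps its sign, and grows by a factor at least $\lambda'$ at each step. So $X$ leaves $K$ within $C\sqrt m$ steps, on the side given by the sign of $G$. The choice of $\eta$ and the invariance of $U_*$ conclude the proof.
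\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:reg}]
For $w\in H$, let $\omega^0(w)(t)=\sqrt2\int_0^te^{(t-s)A}w(s)\,ds$. Let $\omega^h(w)$ be the solution of the linear part of the scheme, started at $0$ and driven by $w$, extended as a step function of time.

When $w$ is white noise, the $j$-th Fourier mode contributes at most $C\min(h,j^{-2})$ to the variance of $(\omega^h-\omega^0)(t_k,\xi)$. This variance is thus at most $Ch^{1/2}$. Spatial increments of both fields have variance at most $C|\xi-\xi'|$. We interpolate, apply Kolmogorov's criterion in $\xi$, take a union bound over the grid, and use the H\"older continuity of $\omega^0$ in time. This shows that all moments of $\sup_t\|\omega^h(t)-\omega^0(t)\|$ are $O(h^{1/5})$. By the Borel--Cantelli lemma,
\[
\bigl(\omega^0,\ (h^{-1/8}(\omega^h-\omega^0))_{h>0}\bigr)
\]
is a Gaussian variable in the product of $C([0,1];E)$ with a $c_0$-sum of separable spaces of piecewise continuous paths. Let $B$ be its support. Since $\omega^0$ is injective, the Cameron--Martin space is $H$. The maps $\omega^h$ are bounded on $B$, and converge to $\omega^0$ in operator norm.

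Consider \eqref{eq:split}. Put $f_h(z)=(\Phi_h(z)-z)/h=h^{-1}\int_0^hf(\Phi_t(z))dt$, and $\omega^k=\omega^h(w)(t_k)$. Then $r^k=X^k-\omega^k$ solves
\[
r^{k+1}=S_h\bigl(r^k+hf_h(r^k+\omega^k)\bigr),\qquad r^0=x .
\]
The function $\Phi_h$ is increasing, $|f_h(z)|\le C(1+|z|^3)$, and $zf_h(z)\le0$ for $|z|\ge1$. Hence, for real $r$ and $\omega$,
\[
|r+hf_h(r+\omega)|\le|r|+Ch(1+|\omega|^3).
\]
The operator $S_h$ is positive and contracting on $E$, and $\|S_h^k-e^{t_kA}\|_{E\to E}\le C/k$, by the rational approximation of analytic semigroups \cite[Chapter~9]{Thomee}. Therefore
\[
\|r^k\|\le\|S_h^k\|_{E\to E}\|x\|+C(1+\|w\|_B^3).
\]
Since $\|e^A\|_{E\to E}<1$, this gives the growth bound for small $h$.

The functions $f_h$ converge to $f$ locally uniformly, with all derivatives. Compare the discrete and continuous Duhamel formulas, using the bound on $S_h^k-e^{t_kA}$ and the convergence of $\omega^h$. Gronwall's lemma shows that $F_h\to F_0$ uniformly on bounded sets, and so the growth bound holds for $F_0$ too. Differentiating the recursion bounds the derivatives of each order on bounded sets, uniformly in $h$. By interpolation, the derivatives also converge. Compactness of $\psi$ follows from parabolic smoothing, and $x_-$ is linearly stable.

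For \eqref{eq:dg}, the recursion is $r^{k+1}=e^{hA}r^k+R_h\bar f(r^k+\omega^k,r^{k+1}+\omega^{k+1})$. The growth bound is immediate, since $\bar f$ is bounded. The rest of the argument is the same, because $\bar f(z,z)=f_\flat(z)$ and $\|\omega^{k+1}-\omega^k\|\le2h^{1/8}\|w\|_B$.
\end{proof}

\end{document}
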